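\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Lw}{L_{\omega_1\omega}}
\newcommand{\ran}{\operatorname{ran}}

\title{What can be forced on $\aleph_2$ and $\aleph_3$:\\ A general principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract}.\quad
By Keisler's completeness theorem, a sentence of $\Lw(Q_1)$ has a model as soon as it can be forced to have one. We find the corresponding theorems at the next two cardinals. Suppose it is consistent in $\omega$-logic that a sentence of $\Lw(Q_1,Q_2)$ has a model. Then one fixed proper forcing which preserves $\aleph_2$ adds a model. If this is consistent with CH, a model can be built outright from a morass. For $\Lw(Q_1,Q_2,Q_3)$ and CH, one countably closed forcing adds all the consistent models. The main theorem \ref{main}, on extensions of countable models of set theory, is stated in \S1. The completeness theorems are deduced in \S2, and \S\S3--5 contain the proof.

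\bigskip
\noindent{\bf Contents}

\medskip\noindent\S1. Correct models.

\smallskip
We consider elementary extensions of a countable model of set theory which add no natural numbers and give the first few alephs their true sizes. Theorem \ref{main} supplies such extensions in three situations.

\medskip\noindent\S2. Applications.

\smallskip
We prove completeness theorems for infinitary logic with two and three cardinality quantifiers. In particular, in $L$ the existence of a model of size $\aleph_2$ for a sentence of $\Lw$ is a $\Sigma^1_1$ property.

\medskip\noindent\S3. Chains and types.

\smallskip
After an overview we define our approximations and state their amalgamation properties. Theorem \ref{main} is derived from these.

\medskip\noindent\S4. Proofs.

\smallskip
We prove the results of \S3 other than Propositions \ref{node} and \ref{twin}.

\medskip\noindent\S5. Proof of Proposition \ref{twin}.

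\smallskip
We reduce countably many variables to one, and obtain the two remaining propositions.

\bigskip
\noindent{\bf Notation}

\smallskip
Stronger forcing conditions are larger. An {\em algebra} on a set is a countable family of finitary operations on it, constants being allowed. $Q_kx$ means ``there are at least $\aleph_k$ many $x$''.

$T$ is ZFC without the power set axiom (with collection and the well-ordering principle), together with the axiom ``$V_{\omega+\omega}$ exists''. Thus $H(\beth_\omega^+)\models T$, and $T$ proves that each $H(\aleph_n)$ and its finitely iterated power sets exist. Models of $T$ may be ill-founded, and need not be $\omega$-models. If $M\models T$, $\Omega\in M$ and $u$ is any finite set, then $\Omega^u$ is the corresponding power of $\Omega$ in $M$, with its coordinates labelled by $u$.

\section{Correct models}

Shelah, Laflamme and Hart \cite{SLH} give a principle which replaces certain forcing constructions of objects of size $\lambda^+$ by constructions in the ground model. Its user must first find a suitable partial order of small approximations and prove that they amalgamate. This leaves the prior question of which objects can be obtained from approximations at all.

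At $\aleph_1$ Keisler \cite{Ke} answered this question for objects described in $\Lw(Q_1)$: all the consistent ones can. We give the same answer at $\aleph_2$ and, under CH, at $\aleph_3$. The approximations will be extracted from an arbitrary countable model of set theory which believes that the object exists.

\begin{defn}
Let $M$ be a countable model of $T$. An {\em $n$-correct extension} of $M$ is an elementary extension $N$ such that:
\begin{enumerate}
\item $N$ has the same natural numbers as $M$;
\item for $1\le k\le n$ and $S\in N$, we have $N\models |S|\ge\aleph_k$ iff $S$ has at least $\aleph_k$ elements in the real world.
\end{enumerate}
\end{defn}

The existence of 1-correct extensions is classical \cite{KM,Ke}. A 2-correct extension need not exist. If $M$ contains $\aleph_2$ reals, or a Kurepa tree, such an extension produces the same thing in the real world. See \cite{FHK} for the resulting failures of absoluteness.

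\begin{theorem}\label{main}\mbox{}
\begin{enumerate}
\item There is a proper forcing $\PP$ of size $2^{\aleph_1}$ which preserves $\aleph_2$ and forces that every countable model of $T$ lying in $V$ has a 2-correct extension.
\item Assume $\CH$. There is a countably closed forcing $\QQ$ of size $2^{\aleph_2}$ which preserves $\aleph_2$ and $\aleph_3$ and forces that every countable model of $T+\CH$ has a 3-correct extension.
\item If there is a simplified $(\omega_1,1)$-morass, then every countable model of $T+\CH$ has a 2-correct extension.
\end{enumerate}
\end{theorem}

Under GCH both forcings preserve all cardinals. The hypothesis of (3) holds in $L$ \cite{De,Ve}. It cannot be replaced by $\Diamond$, which gives the principle of \cite{SLH} at $\aleph_2$, since $\Diamond$ holds in Silver's model with no Kurepa trees \cite{Si}.

The closest earlier results known to us are Jensen's cardinal transfer theorems in $L$; see \cite{De,Ve} for gap two. They concern first order theories, and so do not give the first clause of correctness, which is what allows types to be omitted. The recursion along the morass in (3) follows the pattern of those proofs. For (1) and (2) we use Todor\v cevi\'c's method of models as side conditions \cite{To}, in the two-type form due to Neeman \cite{Ne}. That form has been used to add particular objects of size $\aleph_2$ one at a time, as in \cite{VV}.

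We have not reached every $n$. We do not know whether (1) holds with 3 in place of 2, or whether (2) holds with 4 in place of 3 for models of GCH.

All our extensions will be ultrapowers of the following kind.

\begin{defn}
Let $M\models T$ be countable, let $\Omega\in M$ be nonempty, and let $J$ be any set. A {\em system of measures on $J$} assigns to each finite $u\subseteq J$ an ultrafilter $U_u$ on the subsets of $\Omega^u$ in $M$, so that:
\begin{enumerate}
\item for $u\subseteq v$, the restriction map $\Omega^v\to\Omega^u$ carries $U_v$ to $U_u$;
\item every function $\Omega^u\to\omega$ in $M$ is constant on a member of $U_u$.
\end{enumerate}
Its {\em ultrapower} $N$ is the direct limit of the ultrapowers of $M$ by the $U_u$, formed with the functions in $M$. For $a\in J$, we write $x_a$ for the class in $N$ of the $a$-th coordinate function.
\end{defn}

\begin{lemma}\label{count}
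If $\omega_n^N$ has at least $\aleph_n$ elements, then $N$ is an $n$-correct extension of $M$.
\end{lemma}

\begin{proof}
\L o\'s's theorem holds because $M$ satisfies collection and choice, and (2) says that no natural numbers are added. Let $\lambda_k$ be the true cardinality of $\omega_k^N$. Then $\lambda_0=\aleph_0$. Also $\lambda_{k+1}\le\lambda_k^+$, since $\omega_{k+1}^N$ is a linear order in which each point has at most $\lambda_k$ predecessors. As $\lambda_n\ge\aleph_n$, we get $\lambda_k=\aleph_k$ for all $k\le n$. Finally, for $S\in N$ and $1\le k\le n$, $N$ contains an injection of $\omega_k$ into $S$ or an injection of $S$ into $\omega_{k-1}$.
\end{proof}

\section{Applications}

We code sentences of $\Lw(Q_1,\dots,Q_n)$ by reals. Let $T'$ be $T$ or $T+\CH$. Call a sentence $\psi$ {\em $\omega$-consistent with $T'$} if there is a countable $\omega$-model $M$ of $T'$ such that $\psi\in M$ and $M\models$ ``$\psi$ has a model''. This is a $\Sigma^1_1$ property of the code, so it is absolute. By the completeness theorem for $\omega$-logic, it says that the existence of a model of $\psi$ cannot be refuted in $\omega$-logic from $T'$ and the diagram of the code.

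\begin{lemma}\label{sound}
Let $\psi$ be a sentence of $\Lw(Q_1,\dots,Q_n)$.
\begin{enumerate}
\item If $\psi$ has a model, then it is $\omega$-consistent with $T$, and with $T+\CH$ if $\CH$ holds.
\item If some witness $M$ to the $\omega$-consistency of $\psi$ has an $n$-correct extension $N$, then $\psi$ has a model.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the L\"owenheim--Skolem theorem, $\psi$ has a model of size at most $\aleph_n$. Take a countable elementary submodel of $H(\beth_\omega^+)$ containing $\psi$.

(2) $N$ is an $\omega$-model, and it contains a structure which it believes to satisfy $\psi$. By induction on the subformulas of $\psi$, satisfaction in this structure as computed by $N$ is true satisfaction. Countable conjunctions are handled by the standardness of $\omega$, and the quantifiers $Q_k$ by correctness.
\end{proof}

\begin{theorem}\label{two}
For a sentence $\psi$ of $\Lw(Q_1,Q_2)$ the following are equivalent:
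\begin{enumerate}
\item[(a)] $\psi$ has a model in some forcing extension;
\item[(b)] $\psi$ is $\omega$-consistent with $T$;
\item[(c)] $\PP$ forces that $\psi$ has a model.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{three}
Assume $\CH$. For a sentence $\psi$ of $\Lw(Q_1,Q_2,Q_3)$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\psi$ has a model in some forcing extension satisfying $\CH$;
\item[(b)] $\psi$ is $\omega$-consistent with $T+\CH$;
\item[(c)] $\QQ$ forces that $\psi$ has a model.
\end{enumerate}
If $Q_3$ does not occur in $\psi$ and there is a simplified $(\omega_1,1)$-morass, these are also equivalent to:
\begin{enumerate}
\item[(d)] $\psi$ has a model.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of both theorems]
(a) implies (b) by Lemma \ref{sound}(1), applied in the extension, and the absoluteness of (b). From (b) we get (c), and also (d) under its hypotheses, by Theorem \ref{main} and Lemma \ref{sound}(2). Each of (c) and (d) implies (a).
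\end{proof}

Sentences of $\Lw(Q_1,Q_2)$ can describe Kurepa families, families of $\aleph_2$ functions from $\omega_1$ to $\omega$ any two of which agree only finitely often, the strong chains of \cite{Ko}, and models of size $\aleph_2$ of a given theory omitting countably many given types.

Theorem \ref{two} says that the way in which such an object was first shown to be consistent is immaterial. The proof may have collapsed cardinals, or used Martin's Maximum or large cardinals. As long as it yields an $\omega$-model, the object can be added to any model of GCH without collapsing cardinals, together with all the other such objects. By Theorem \ref{three}, those which can be forced along with CH already exist in $L$, provided that the sentence is in $L$.

\begin{cor}
Assume $\CH$ and that there is a simplified $(\omega_1,1)$-morass. Then for sentences of $\Lw$, having a model of size $\aleph_2$ is a $\Sigma^1_1$ property. It is absolute between transitive models of ZFC satisfying these two hypotheses. In $V^{\QQ}$, having a model of size $\aleph_3$ is a $\Sigma^1_1$ property.
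\end{cor}

\begin{proof}
Apply Theorem \ref{three} to $\psi\wedge Q_kx\,(x=x)$, noting that $\QQ$ adds no sentences.
\end{proof}

We also obtain two-cardinal theorems with types omitted. A model has {\em type} $(\mu,\lambda)$ if it has size $\mu$ and a distinguished predicate $P$ has size $\lambda$.

\begin{cor}
Let $\psi$ be a sentence of $\Lw$ and let $\lambda$ be infinite.
\begin{enumerate}
\item If $\psi$ has a model of type $(\lambda^{++},\lambda)$, then in $V^{\PP}$ it has one of type $(\aleph_2,\aleph_0)$. If $2^\lambda=\lambda^+$ and there is a simplified $(\omega_1,1)$-morass, it has one in $V$.
\item If $\psi$ has a model of type $(\lambda^{+++},\lambda)$, and $\CH$ and $2^\lambda=\lambda^+$ hold, then in $V^{\QQ}$ it has one of type $(\aleph_3,\aleph_0)$.
\end{enumerate}
\end{cor}

\begin{proof}
After $\lambda$ is collapsed to $\omega$, the given model has the desired type, and $\CH$ holds if $2^\lambda=\lambda^+$ held. The type is expressible with the quantifiers $Q_k$. Now use Lemma \ref{sound} and Theorem \ref{main} as above.
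\end{proof}

Theorem \ref{main} allows $M$ to have nonstandard natural numbers, so it applies to finitary logic too. For example, in $V^{\QQ}$ a countable set of sentences of $L(Q_1,Q_2,Q_3)$ has a model iff it is consistent with $T+\CH$, in the ordinary sense, that a structure named by a new constant satisfies each of them. So this logic is countably compact and recursively axiomatizable there. By \cite{Sh}, even the countable compactness of $L(Q_1,Q_2)$ is not provable in ZFC.

\section{Chains and types}

\noindent{\bf General overview}

\medskip
To show that a forcing with side conditions preserves a cardinal, one takes a condition which mentions an elementary submodel $Q$, reflects it into $Q$, and amalgamates it with its reflection. We will carry out this argument twice in parallel: once in $V$, and once inside the countable model $M$.

A condition consists of a configuration of elementary submodels in $V$, together with information about a configuration of the same shape in $M$. The shape of an amalgam depends only on the shapes of its two parts, so the two arguments stay in step. The submodels in $V$ serve as labels, and the submodels in $M$ become the generators of the ultrapower.

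With finite configurations this proves (1). With countable configurations $\aleph_1$ is preserved by closure, and the two sizes of submodels can be used for $\aleph_2$ and $\aleph_3$. The price is that we must amalgamate complete types over $M$ without adding natural numbers. This is done by Proposition \ref{twin}, which also supplies the successor step along a morass.

\bigskip
\noindent{\bf Chains}

\medskip
The notions here, and the amalgam in Proposition \ref{amalg}, are Neeman's \cite{Ne}. We include proofs because we need to know that the construction depends only on patterns. Everything up to Proposition \ref{amalg} is provable in $T+\kappa^{<\kappa}=\kappa$, so it can be used both in $V$ and in $M$.

Let $\kappa$ be $\aleph_0$ or $\aleph_1$, assume $\kappa^{<\kappa}=\kappa$, and put $H=H(\kappa^{++})$.

\begin{defn}
A {\em node} is an elementary submodel of $(H,\in)$ which is closed under sequences of length less than $\kappa$ and is of one of two {\em kinds}. A {\em small} node has size $\kappa$. A {\em transitive} node $W$ is transitive, and is the union of a continuous increasing sequence $(w_i:i<\kappa^+)$ of sets of size $\kappa$ with each $w_i\in W$.
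\end{defn}

\begin{lemma}\label{nodes}\mbox{}
\begin{enumerate}
\item If $A\in B$ are nodes, and $A$ is small or $B$ is transitive, then $A\subseteq B$.
\item If $Z$ is small, $W$ is transitive and $W\in Z$, then $Z\cap W$ is a small node which belongs to $W$.
\item For any algebra on $H$, there are nodes of both kinds closed under it.
\end{enumerate}
\end{lemma}

\begin{defn}
A {\em chain} is a finite, possibly empty, sequence of nodes $A_0\in A_1\in\cdots$ with the following property. If a small node $Z$ is preceded by some transitive node, and $W$ is the last such, then $d(Z)=Z\cap W$ occurs in the sequence.

The {\em pattern} of a chain consists of its length, the kind of node in each position, and the function on positions induced by $d$.
\end{defn}

A chain is ordered by rank, so we identify it with its set of nodes. By Lemma \ref{nodes}, a transitive node contains all earlier nodes. In the definition we have $W\in Z$, so $d(Z)$ precedes $W$.

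\begin{lemma}\label{pattern}
Let $s$ be a chain. If $Z\in s$ is small and $W\in s$ is transitive, then $Z\cap W\in s$. The position of $Z\cap W$, and the relation $\in$ between positions, are determined by the pattern of $s$. Hence the pattern of $s$ determines which sets of positions form chains, and the patterns of these.
\end{lemma}

\begin{prop}\label{amalg}
Suppose that $s$ and $t$ are chains, $Q\in s$, and $s\cap Q\subseteq t\subseteq Q$. There is a chain $s*t\supseteq s\cup t$ whose other nodes have the form $Z\cap W$, with $Z\in s$ small and $W\in t$ transitive. Its pattern, and the positions of $s$ and $t$ in it, depend only on the patterns of $s$ and $t$, the position of $Q$ in $s$, and the positions of $s\cap Q$ in $t$.
\end{prop}

In $V$ we also use the following consequence of Lemma \ref{nodes}(3). For large regular $\theta$, any element of $H(\theta)$ belongs to some $Q^*\prec H(\theta)$ such that $Q^*\cap H$ is a node of a prescribed kind. Indeed, take a node closed under the restrictions to $H$ of the Skolem terms with the given parameter, and form its Skolem hull.

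\begin{proof}[\bf Proof of Theorem \ref{main}(1)]
Take $\kappa=\aleph_0$. Let $\mathcal M$ be the set of models of $T$ with universe $\omega$. For $M\in\mathcal M$ we use $\Omega=H(\aleph_2)^M$.

Working in $M$, call a set $A$ of chains of a single pattern {\em stationary} if, for every algebra on $\Omega$, some member of $A$ has all its nodes closed under that algebra. A countable union of algebras is an algebra. So the nonstationary sets form a $\sigma$-ideal in $M$.

A condition in $\PP$ is a pair $(s,(A_M:M\in c))$ such that:
\begin{itemize}
\item $s$ is a chain in $V$, and in every $M\in\mathcal M$ the set of all chains with the pattern of $s$ is stationary;
\item $c\subseteq\mathcal M$ is finite, and each $A_M$ is, in $M$, a stationary set of chains with the pattern of $s$.
\end{itemize}
We regard $A_M$ as a subset of $\Omega^s$. A stronger condition has $s'\supseteq s$ and $c'\supseteq c$, and for $M\in c$ every member of $A'_M$ restricts to a member of $A_M$. The empty condition belongs to $\PP$, and $\PP\subseteq H(\aleph_2)$.

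\medskip\noindent{\em Claim 1. If the chain $s$ of a condition is contained in a node $Q$, then some stronger condition has $Q$ in its chain.}

\smallskip
Let $r=\{Q\}*s$. Fix $M\in\mathcal M$ and a stationary set $A$ of chains in $M$ with the pattern of $s$. Given an algebra in $M$, choose $a\in A$ whose nodes are closed under it. Then choose a closed node $\hat Q\supseteq a$ of the same kind as $Q$. The chain $\{\hat Q\}*a$ has the pattern of $r$, has closed nodes, and restricts to $a$.

So the chains with the pattern of $r$ which restrict into $A$ form a stationary set. Apply this with $A=A_M$ for $M\in c$, and with $A$ the set of all chains with the pattern of $s$ for the other $M$. This gives a condition with chain $r$.

\medskip\noindent{\em Claim 2. Suppose $\PP\in Q^*\prec H(\theta)$ and $Q=Q^*\cap H$ is a node. Then every condition with $Q$ in its chain is $(Q^*,\PP)$-generic.}

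\smallskip
Let $D\in Q^*$ be dense, and let $(s,(A_M:M\in c))\in D$ with $Q\in s$. It suffices to find a compatible member of $D\cap Q^*$. By elementarity there is $(t,(A'_M:M\in c'))\in D\cap Q^*$ such that $t$ has the pattern of $s$, the nodes of $s\cap Q$ occupy the same positions in $t$ as in $s$, and $A'_M=A_M$ for $M\in c\cap Q^*$. As $c'\subseteq Q^*$, the two assignments agree on $c\cap c'$. Let $r=s*t$.

Fix $M\in\mathcal M$ and a stationary set $A$ of chains in $M$ with the pattern of $s$. We show that the chains with the pattern of $r$ whose restrictions to $s$ and to $t$ both lie in $A$ form a stationary set.

Work in $M$. Given an algebra, let $B$ be the set of members of $A$ all of whose nodes are closed under it. By stationarity there is $a\in B$ whose nodes are elementary in $(\Omega,\in,B)$. Let $\hat Q$ be its node in the position of $Q$. By Lemma \ref{pattern}, $a\cap\hat Q$ occupies the positions of $s\cap Q$. By elementarity there is $a'\in B\cap\hat Q$ which agrees with $a$ in these positions. Then $a*a'$ has the pattern of $r$, has closed nodes, and restricts to $a$ and $a'$.

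Apply this with $A$ equal to $A_M$ or $A'_M$ where one of these is defined, and to the set of all chains with the pattern of $s$ otherwise. We get a common extension of the two conditions, which proves the claim.

\medskip
The two claims for small $Q$ show that $\PP$ is proper. For transitive $Q$ they show that a name for a function $\omega_1\to\omega_2$ is densely often forced to have range in some ordinal $Q^*\cap\omega_2<\omega_2$. So $\aleph_2$ is preserved.

Let $G$ be generic, let $J$ be the union of its chains, and fix $M\in\mathcal M$. It is dense to have $M\in c$. For finite $u\subseteq J$, put $B\in U_u$ if some condition in $G$ has $u\subseteq s$ and $M\in c$, and all members of $A_M$ restrict into $B$. Since the nonstationary sets form a $\sigma$-ideal in $M$, we can always shrink $A_M$ to make a given function into $\omega$ constant. Hence the $U_u$ form a system of measures.

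By Claim 1, $J$ contains $\aleph_2$ transitive nodes. Any two of them lie on a common chain, say with $W\in W'$. Then $x_W\cap\omega_2<x_{W'}\cap\omega_2$ in the ultrapower. Now apply Lemma \ref{count}.
\end{proof}

\bigskip
\noindent{\bf Types}

\medskip
For the rest of this section $\kappa=\aleph_1$, $M$ is a countable model of $T+\CH$, and $\Omega=H(\aleph_3)^M$.

We generate our measures by forcing over $M$ with {\em filters} instead of with sets. The advantage is that every function in $M$ then induces a projection of forcing notions.

\begin{defn}
For a nonempty $X\in M$ of size less than $\beth_\omega$ in $M$, let $\FF(X)$ be the set of proper countably complete filters on $X$ in the sense of $M$, ordered by inclusion.

A {\em generic ideal on $X$} is a set $\CG\subseteq\FF(X)$ which is directed upward, is closed downward, and meets every cofinal subset of $\FF(X)$ lying in $M$.

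For $h:X\to Y$ in $M$, put $h_*F=\{B\subseteq Y:h^{-1}[B]\in F\}$. Let $h_*\CG$ be the downward closure of $\{h_*F:F\in\CG\}$.
\end{defn}

By genericity $\bigcup\CG$ is an ultrafilter on the subsets of $X$ in $M$, and every function $X\to\omega$ in $M$ is constant on one of its members. ``Almost everywhere'' refers to this ultrafilter. If $h=h'$ almost everywhere, then $h_*\CG=h'_*\CG$. Also, if $F\in h_*\CG$, then the filter generated by the preimages of the members of $F$ belongs to $\CG$. We call it the {\em pullback} of $F$.

\begin{lemma}\label{proj}
Let $h:X\to Y$ be in $M$.
\begin{enumerate}
\item If $\CG$ is a generic ideal on $X$, then $h_*\CG$ is a generic ideal on $Y$.
\item Suppose that $\mathcal H$ is a generic ideal on $Y$, $F\in\FF(X)$ and $h_*F\in\mathcal H$. Then every cofinal $D\subseteq\FF(X)$ in $M$ contains some $F'\supseteq F$ with $h_*F'\in\mathcal H$.
\item Under the hypotheses of (2), there is a generic ideal $\CG$ on $X$ with $F\in\CG$ and $h_*\CG=\mathcal H$.
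\end{enumerate}
\end{lemma}

For an algebra $f$ on $\Omega$ in $M$, let $K_f$ be the set of $x\in\Omega$ which are closed under $f$ and under $\omega$-sequences. These sets generate a filter $K\in\FF(\Omega)$.

\begin{defn}
A {\em type on $J$} is a family $p$ of generic ideals $p_u$ on $\Omega^u$, for finite $u\subseteq J$, such that restriction carries $p_v$ to $p_u$ whenever $u\subseteq v$.

The ultrafilters $\bigcup p_u$ form a system of measures. We write $p\models\varphi$ if $\varphi$ holds in its ultrapower. An index $a\in J$ is {\em closed in $p$} if $K\in p_{\{a\}}$. A bijection $\pi:J\to J'$ carries $p$ to a type $\pi p$ on $J'$.
\end{defn}

The union of a directed family of types is a type. By Lemma \ref{proj}(1), a generic ideal on $X$ together with any family of functions $X\to\Omega$, each lying in $M$, induces a type.

\begin{prop}\label{node}
Let $p$ be a type on a countable set $J$, and let $q\notin J$. Then $p$ extends to a type on $J\cup\{q\}$ in which $q$ is closed, $x_q$ is a node of a prescribed kind, and $x_a\in x_q$ for all $a\in J$.
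\end{prop}

\begin{prop}\label{twin}
Let $p$ be a type on a countable set $J$, and let $q\in J$ be closed in $p$. Let $\pi:J\to J'$ be a bijection which is the identity on $J\cap J'$, and suppose that $p\models x_a\in x_q$ for all $a\in J\cap J'$. Then $p$ and $\pi p$ have a common extension $p^*$ on $J\cup J'$ such that $p^*\models x_b\in x_q$ for all $b\in J'$.
\end{prop}

\begin{proof}[\bf Proof of Theorem \ref{main}(3)]
We use a simplified morass in its neat form \cite{Ve}. It provides ordinals $\theta_\alpha$ for $\alpha\le\omega_1$, with $\theta_0=1$, $\theta_{\omega_1}=\omega_2$ and the others countable. It also provides sets $\mathcal F_{\beta\alpha}$ of increasing maps $\theta_\beta\to\theta_\alpha$ for $\beta<\alpha$, such that:
\begin{enumerate}
\item[(i)] $\mathcal F_{\beta\alpha}=\{g\circ h:h\in\mathcal F_{\beta\gamma},\ g\in\mathcal F_{\gamma\alpha}\}$ whenever $\beta<\gamma<\alpha$;
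\item[(ii)] $\mathcal F_{\alpha,\alpha+1}=\{\mathrm{id},f\}$, where for some $\delta<\theta_\alpha$ the map $f$ is the identity below $\delta$ and $f(\delta)\ge\theta_\alpha$;
\item[(iii)] if $\alpha$ is a limit and $f_i\in\mathcal F_{\beta_i\alpha}$ for $i=1,2$, then there are $\gamma<\alpha$, $g\in\mathcal F_{\gamma\alpha}$ and $h_i\in\mathcal F_{\beta_i\gamma}$ with $f_i=g\circ h_i$;
\item[(iv)] for $\alpha>0$, $\theta_\alpha$ is the union of the ranges of the maps into it.
\end{enumerate}

We define types $p^\alpha$ on $\theta_\alpha$ so that $p^\alpha$ extends $fp^\beta$ for all $f\in\mathcal F_{\beta\alpha}$. We also require that in $p^\alpha$ every index is closed, every $x_\tau$ is a small node, and $x_\sigma\in x_\tau$ for $\sigma<\tau$.

Proposition \ref{node}, with $J=\emptyset$, gives $p^0$. At a successor, take $f$ and $\delta$ as in (ii). Apply Proposition \ref{twin} to the type $fp^\alpha$ on $J=f[\theta_\alpha]$, with $q=f(\delta)$, $J'=\theta_\alpha$ and $\pi=f^{-1}$. Here $J\cap J'=\delta$, and $J\cup J'=\theta_{\alpha+1}$ by (i) and (iv). Let $p^{\alpha+1}$ be the resulting type. In it, $x_\sigma\in x_q\subseteq x_\tau$ whenever $\sigma<\theta_\alpha$ and $\tau\ge q$, so the requirements persist.

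At a limit $\alpha\le\omega_1$, the types $fp^\beta$ for $\beta<\alpha$ and $f\in\mathcal F_{\beta\alpha}$ form a directed family, by (iii) and the inductive hypothesis. Their domains cover $\theta_\alpha$ by (iv). Let $p^\alpha$ be their union.

In the ultrapower of $p^{\omega_1}$, the ordinals $x_\tau\cap\omega_2$ for $\tau<\omega_2$ are strictly increasing. Apply Lemma \ref{count}.
\end{proof}

For the remaining part we assume $\CH$ in $V$.

\begin{defn}
A {\em configuration} is a countable set $s$ of nodes of $V$ such that every finite subset of $s$ is contained in a chain $s_0\subseteq s$.

An {\em $M$-realization} of $s$ is a type $p$ on $s$ in which every index is closed, and such that for each chain $s_0\subseteq s$,
\[
p\models\text{``$(x_A:A\in s_0)$ is a chain with the pattern of $s_0$''.}
\]
\end{defn}

\begin{lemma}\label{complete}
Suppose that $s$ and $t$ are configurations, $Q\in s$, and $s\cap Q\subseteq t\subseteq Q$. There is a configuration $s*t\supseteq s\cup t$ with the following property, for every $M$. If $p$ is a type on $s\cup t$ whose restrictions realize $s$ and $t$, and $p\models x_A\in x_Q$ for all $A\in t$, then $p$ extends to an $M$-realization of $s*t$.
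\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{main}(2)]
Let $\mathcal M$ be the set of models of $T+\CH$ with universe $\omega$. For configurations, write $s\sqsubseteq s'$ if $s\subseteq s'$ and, for every $M\in\mathcal M$, every $M$-realization of $s$ extends to one of $s'$. This is a partial order.

A condition in $\QQ$ is a pair $(s,(p^M:M\in c))$, where $\emptyset\sqsubseteq s$, $c\subseteq\mathcal M$ is countable, and $p^M$ is an $M$-realization of $s$. A stronger condition has $s\sqsubseteq s'$ and $c\subseteq c'$, and extends each $p^M$.

If $s_0\sqsubseteq s_1\sqsubseteq\cdots$, then $s_i\sqsubseteq\bigcup_j s_j$, since a realization can be extended one step at a time. So $\QQ$ is countably closed. Clearly $\QQ\subseteq H(\aleph_3)$.

Suppose $s\subseteq Q$ for a node $Q$. Proposition \ref{node} and Lemma \ref{complete} give $s\sqsubseteq\{Q\}*s$. Thus a condition with configuration $s$ has an extension which mentions $Q$.

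Next suppose that $\QQ\in Q^*\prec H(\theta)$ and that $Q=Q^*\cap H$ is a node. We show that every condition which mentions $Q$ is $(Q^*,\QQ)$-generic. Let $D\in Q^*$ be dense, and let $(s,(p^M:M\in c))\in D$ with $Q\in s$. Fix a bijection $e:m\to s$, where $m\le\omega$. Consider the following data:
\begin{itemize}
\item the restriction of $e$ to $e^{-1}[s\cap Q]$;
\item the set of finite sequences from $m$ which $e$ maps to chains, with the patterns of those chains;
\item the family $(e^{-1}p^M:M\in c)$ of types on $m$.
\end{itemize}
The first item is a countable subset of $Q$, and the others are hereditarily countable. As $Q$ is closed under $\omega$-sequences, they all belong to $Q$. By elementarity, $Q^*$ contains a member of $D$, with configuration $t$ say, and a bijection $e':m\to t$ giving the same data.

Put $\pi=e'\circ e^{-1}$. Then $s\cap t=s\cap Q\subseteq t\subseteq Q$, and $\pi$ is the identity on $s\cap t$. Also $\pi$ carries the realizations of $s$ onto the realizations of $t$, and the reflected condition is $(t,(\pi p^M:M\in c))$.

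Let $M\in\mathcal M$, and let $p$ be any $M$-realization of $s$. By Lemma \ref{pattern}, $p\models x_A\in x_Q$ for $A\in s\cap Q$. Proposition \ref{twin}, followed by Lemma \ref{complete}, gives a realization of $s*t$ extending both $p$ and $\pi p$. Hence $s\sqsubseteq s*t$ and $t\sqsubseteq s*t$. Taking $p=p^M$ for $M\in c$, we see that the two conditions are compatible.

Small nodes $Q$ now show that $\aleph_2$ is preserved, and transitive nodes show that $\aleph_3$ is preserved.

Finally, fix $M\in\mathcal M$. It is dense to have $M\in c$, because $\emptyset\sqsubseteq s$. The union of the types $p^M$ occurring in a generic set is a type whose domain contains $\aleph_3$ transitive nodes $W$. In its ultrapower the ordinals $x_W\cap\omega_3$ are distinct, so Lemma \ref{count} applies. As $\QQ$ adds no countable models, the proof is complete.
\end{proof}

\section{Proofs}

\begin{proof}[\bf Proof of Lemma \ref{nodes}]
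Part (1) holds because every node includes $\kappa$.

For (2), choose the sequence $(w_i:i<\kappa^+)$ for $W$ inside $Z$. The set $\delta=Z\cap\kappa^+$ is a limit ordinal below $\kappa^+$, and
\[
Z\cap W=\bigcup_{i<\delta}w_i=w_\delta\in W.
\]
Since $W\in Z$, we have $Z\cap W\prec W$. Closure under short sequences passes to intersections.

For (3), a small node is obtained by closing off in $\kappa$ steps. For a transitive node, take a continuous increasing sequence $(w_i:i<\kappa^+)$ in which $w_0$ and each $w_{i+1}$ are small nodes closed under the algebra, and $w_i\in w_{i+1}$. The union is an elementary submodel which includes $\kappa^+$, so it is transitive. It is closed under sequences of length less than $\kappa$, because each such sequence lies in some $w_{i+1}$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{pattern}]
If $Z$ precedes $W$, then $Z\cap W=Z$. Otherwise the last transitive node before $Z$ includes $W$, so $Z\cap W=d(Z)\cap W$, and we use induction on the position of $Z$.

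It remains to describe $s\cap Q$ for $Q\in s$. If $Q$ is transitive, this is the set of nodes before $Q$. Suppose that $Q$ is small, and put $Q_0=Q$. As long as $Q_i$ is preceded by a transitive node, let $W_{i+1}$ be the last such and put
\[
Q_{i+1}=d(Q_i)=Q\cap W_{i+1}.
\]
The process ends at some $Q_l$. For $i<l$, let $I_i$ be the interval $[W_{i+1},Q_i)$ of $s$. Let $I_l$ be the set of nodes before $Q_l$.

By Lemma \ref{nodes}(1), the nodes of $I_i$ belong to $Q_i$, and hence to $Q$. Every other node before $Q$ lies in an interval $[Q_{i+1},W_{i+1})$. Such a node belongs to $W_{i+1}$ and not to $Q_{i+1}$, so it does not belong to $Q$. Thus $s\cap Q=\bigcup_{i\le l}I_i$, and this is determined by the pattern.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{amalg}]
If $Q$ is transitive, let $s*t$ consist of $t$ followed by the nodes of $s$ from $Q$ on. This is clearly as required.

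Suppose that $Q$ is small, and keep the notation of the preceding proof. The nodes $W_l,\dots,W_1$ belong to $t$. They divide $t$ into consecutive intervals $t_l,\dots,t_0$, where $t_i$ begins with $W_{i+1}$ for $i<l$. We have $I_i\subseteq t_i\subseteq Q_i$, the second inclusion because $Q_i=Q\cap W_i$ for $i>0$. Replacing each $I_i$ in $s$ by $t_i$ therefore arranges $s\cup t$ in a sequence in which each node belongs to the next.

Let $E_i$ be the longest interval of $s$ which begins at $Q_i$ and consists of small nodes. Every $Z\in E_i$ includes $Q_i$, so it contains each node of $t_i$. For every transitive $W\in t_i\setminus s$, insert the nodes
\[
Z\cap W\qquad(Z\in E_i)
\]
immediately before $W$, in the order of $E_i$. Call the result $s*t$.

Each node still belongs to the next. Indeed, the node which preceded $W$, if there was one, lies in $t_i$ and so belongs to $Q_i\cap W$. If $Z\in Z'$ are in $E_i$, then $Z\cap W\in Z'\cap W$ by elementarity and Lemma \ref{nodes}(2). The last inserted node belongs to $W$ by the same lemma.

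We now compute $d$. Let $Y$ be either some $Z\in E_i$ or one of the inserted nodes $Z\cap W$. The last transitive node before $Y$, if there is one, is some $W'\in t_i$, and $Y\cap W'=Z\cap W'$. If $W'\notin s$, this node has been inserted. Otherwise $W'=W_{i+1}$, and this node is $d(Z)$ as computed in $s$. Every other small node has the same last transitive predecessor as it had in $t$, or in $s$ if it is not in $t$.

So $s*t$ is a chain. Both its order and its function $d$ have been described in terms of the data listed in the statement.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{proj}]
We first work in $M$. Suppose $F\in\FF(X)$ and $h_*F\subseteq G\in\FF(Y)$. Let $F'$ be generated by the sets $A\cap h^{-1}[B]$, for $A\in F$ and $B\in G$. It is countably complete.

If $A\cap h^{-1}[B]\subseteq h^{-1}[C]$, then $(Y\setminus B)\cup C\in h_*F\subseteq G$, and so $C\in G$. Thus $F'$ is proper and $h_*F'=G$. In other words, every extension of $h_*F$ is the image of an extension of $F$.

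It follows that the preimage under $h_*$ of a cofinal subset of $\FF(Y)$ is cofinal, which gives (1). It also follows that $\{h_*F':F\subseteq F'\in D\}$ is cofinal above $h_*F$, which gives (2).

For (3), apply (2) in turn to the countably many cofinal sets in $M$. The resulting increasing sequence generates a generic ideal $\CG$ with $h_*\CG\subseteq\mathcal H$. Both of these ideals on $Y$ are generic, so they are equal.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{complete}]
Consider the pairs of chains $(s_0,t_0)$ with $Q\in s_0\subseteq s$ and $s_0\cap Q\subseteq t_0\subseteq t$. They form a directed family which covers $s$ and $t$. By Lemma \ref{pattern} and the form of the new nodes in Proposition \ref{amalg}, the chain $s_0*t_0$ increases with $(s_0,t_0)$. Let $s*t$ be the union of these chains. It is a configuration.

Let $p$ be as in the statement. For each node $C$ of $s*t$ outside $s\cup t$, choose a representation $C=Z\cap W$, with $Z\in s$ small and $W\in t$ transitive. Extend $p$ by putting $x_C=x_Z\cap x_W$. This defines a type, by Lemma \ref{proj}(1). The new indices are closed, since each $K_f$ is closed under intersections.

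Given a chain $r\subseteq s*t$, take $(s_0,t_0)$ so large that $s_0\cup t_0$ contains the old nodes of $r$, and the chosen representations of its new nodes come from $s_0$ and $t_0$. In the ultrapower, the variables indexed by $s_0$ and $t_0$ form two chains to which Proposition \ref{amalg} applies with the same data. So their amalgam has the pattern of $s_0*t_0$. By Lemma \ref{pattern}, its node in the position of any $C\in r$ is $x_C$, and $(x_C:C\in r)$ is a chain with the pattern of $r$.
\end{proof}

\section{Proof of Proposition \ref{twin}}

We keep $M$ and $\Omega=H(\aleph_3)^M$ as in \S3. Let $Y$ be the set of $\omega$-sequences from $\Omega$, computed in $M$, and note that $Y\subseteq\Omega$.

A type in infinitely many variables cannot be reflected inside $M$ as it stands, because $M$ does not see it as a single object. So we first represent it by one member of $Y$.

\begin{lemma}\label{top}
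Let $p$ be a type on a countable set $J$. There are a generic ideal $\CG$ on $Y$ and numbers $n_a\in\omega^M$, for $a\in J$, such that $p$ is induced by $\CG$ and the functions $y\mapsto y(n_a)$.
\end{lemma}

\begin{proof}
For an algebra $f$ on $\Omega$ in $M$, let $C_f$ be the set of $y\in Y$ whose range is closed under $f$. These sets generate a filter $C\in\FF(Y)$.

We proceed in $\omega$ steps. At each step we have a finite $u\subseteq J$, numbers $n_a$ for $a\in u$, and a filter $F\in\FF(Y)$ with $F\supseteq C$, such that
\[
h_*F\in p_u,\qquad\text{where } h(y)=(y(n_a):a\in u).\tag{$*$}
\]
We begin with $u=\emptyset$ and $F=C$. By Lemma \ref{proj}(2), we can enlarge $F$ into any cofinal set in $M$ while keeping $(*)$. It remains to show that we can add any $b\in J\setminus u$ to $u$.

Put $v=u\cup\{b\}$. Let $F^+$ be the filter on $Y\times\omega$ generated by the sets $A\times\omega$ for $A\in F$. Define $h^+:Y\times\omega\to\Omega^v$ by
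\[
h^+(y,n)=(h(y),y(n)).
\]
We claim that $h^+_*F^+\in p_v$.

Let $B\in h^+_*F^+$, and choose $A\in F$ with $h^+[A\times\omega]\subseteq B$. In $M$, choose $f:\Omega^u\to\Omega$ so that $(\bar z,f(\bar z))\notin B$ whenever there is some $z$ with $(\bar z,z)\notin B$. If $y\in A\cap C_{\{f\}}$, then $f(h(y))=y(n)$ for some $n$, so $(h(y),f(h(y)))\in B$. By the choice of $f$, it follows that
\[
h[A\cap C_{\{f\}}]\times\Omega\subseteq B.
\]
Since $A\cap C_{\{f\}}\in F$, this shows that $h^+_*F^+$ is contained in the pullback of $h_*F$ to $\Omega^v$. That pullback belongs to $p_v$ by $(*)$, and the claim follows.

By countable completeness, the filters which contain some set $Y\times\{n\}$ are cofinal in $\FF(Y\times\omega)$. Lemma \ref{proj}(2) gives such a filter $F'\supseteq F^+$ with $h^+_*F'\in p_v$. Let $n_b$ be the corresponding $n$, and replace $F$ by the image of $F'$ on $Y$. This enlarges $F$, and $(*)$ now holds for $v$.

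Arrange the steps so that every cofinal set in $M$ and every $b\in J$ is treated. The filters we have chosen generate a generic ideal $\CG$. For each finite $u$, its image on $\Omega^u$ is generic and is contained in $p_u$, so it equals $p_u$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{twin}]
Take $\CG$ and $(n_a:a\in J)$ from Lemma \ref{top}. Work in $M$. For a sequence $\bar B=(B_m:m<\omega)$ of subsets of $Y$, let $E_{\bar B}$ be the set of pairs $(y,y')\in Y\times Y$ such that:
\begin{enumerate}
\item[(i)] $\ran y'\subseteq y(n_q)$;
\item[(ii)] $y'(n)=y(n)$ whenever $y(n)\in y(n_q)$;
\item[(iii)] for all $m$, $y\in B_m$ iff $y'\in B_m$.
\end{enumerate}
Countably many sequences $\bar B$ can be merged into one. So these sets generate a countably complete filter $E$, which we shall see is proper. Let $h$ and $h'$ be the two projections of $Y\times Y$.

Given $\bar B$, let $f$ be an algebra of Skolem functions for $(\Omega,\in,B^*)$, where $B^*=\{(m,y):y\in B_m\}$. We claim that
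\[
\{y\in Y:y(n_q)\in K_f\}\subseteq h[E_{\bar B}].\tag{$**$}
\]
Suppose $Q=y(n_q)\in K_f$. Then $Q$ is elementary in $(\Omega,\in,B^*)$ and closed under $\omega$-sequences. It therefore contains both
\[
r=\{(n,y(n)):y(n)\in Q\}\qquad\text{and}\qquad e=\{m:y\in B_m\}.
\]
The sequence $y$ itself witnesses that some $y'\in Y$ extends $r$ and satisfies $\{m:y'\in B_m\}=e$. By elementarity there is such a $y'$ in $Q$. Then $(y,y')\in E_{\bar B}$, which proves $(**)$.

We now leave $M$. Since $q$ is closed in $p$, the pullback of $K$ along $y\mapsto y(n_q)$ belongs to $\CG$. By $(**)$, $h_*E$ is contained in this pullback. So $E$ is proper and $h_*E\in\CG$. Lemma \ref{proj}(3) gives a generic ideal $\CG^*$ on $Y\times Y$ with $E\in\CG^*$ and $h_*\CG^*=\CG$.

By (iii), for every $B\subseteq Y$ in $M$ the sets $h^{-1}[B]$ and $(h')^{-1}[B]$ agree on a member of $E$. So $h_*F=h'_*F$ for every filter $F\supseteq E$. Therefore $h'_*\CG^*=\CG$ as well.

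Let $p^*$ be the type induced by $\CG^*$, where for $a\in J$ the index $a$ is given the function $y(n_a)$ and the index $\pi(a)$ is given the function $y'(n_a)$. If $a\in J\cap J'$, then $y(n_a)\in y(n_q)$ almost everywhere, so these two functions agree almost everywhere by (ii). Thus $p^*$ is well defined. It extends $p$ and $\pi p$ because both images of $\CG^*$ are $\CG$. By (i), it satisfies $x_b\in x_q$ for all $b\in J'$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{node}]
Take $\CG$ and $(n_a:a\in J)$ as before. In $M$, let $E$ be the countably complete filter on $Y\times\Omega$ generated by the sets
\[
\{(y,x):x\text{ is a node of the prescribed kind},\ x\in K_f,\ \ran y\subseteq x\},
\]
as $f$ ranges over algebras. By Lemma \ref{nodes}(3), each of these sets projects onto $Y$. So $E$ is proper, and its image on $Y$ is the trivial filter $\{Y\}$, which belongs to $\CG$.

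By Lemma \ref{proj}(3), there is a generic ideal on $Y\times\Omega$ which contains $E$ and has image $\CG$. The functions $y(n_a)$ for $a\in J$, and $x$ for the index $q$, induce the required type.
\end{proof}

\end{document}
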